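\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\df}{\operatorname{def}}

\title{Counting Triangulated 3-Manifolds, with Smaller Bounds\\ for Spheres and Nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the number of closed simplicial $3$-manifolds with $t$ tetrahedra is $t^{t/10}$, up to exponential factors. We then show that triangulated $3$-spheres, $3$-balls and nuclei grow with a strictly smaller exponent: there are at most $C^t\,t^{(1/10-\delta)t}$ of them, for an absolute $\delta>0$. The best previous exponent for simplicial $3$-spheres was about $0.31$. It also follows that a uniformly random triangulated $3$-manifold has first Betti number $(1/10+o(1))t$.
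\end{abstract}

\section{Introduction}

Tutte's enumeration \cite{Tutte} shows that there are exponentially many triangulations of the $2$-sphere with a given number of triangles. In dimension three, allowing all topological types produces superexponentially many triangulations \cite{ADJ}. Whether the number $s_t$ of simplicial $3$-spheres with $t$ tetrahedra is exponentially bounded is a well-known question \cite{DJ,Gromov}.

Exponential bounds have been proved for subclasses, notably the locally constructible spheres \cite{DJ,BZ} and the $2$-LC manifolds \cite{BP}. Another line of work reformulates the question. Collet, Eckmann and Younan \cite{CEY} reduced it to counting nuclei. Durhuus and Pavelka \cite{DP} recently proved that five classes are either all exponential or all superexponential: nuclei, simplicial $3$-balls, simplicial $3$-spheres, one-vertex generalized triangulations of $S^3$, and special spines of $B^3$. Their theorem does not bound any of these classes. Adiprasito, Lackenby, Souto and Yashfe \cite{ALSY} relate the analogous question for homology spheres to counting graphs with short homology bases. An exponential bound for homology spheres is asserted in \cite{Bou}, but the later literature treats the question as open, and we do not use that claim.

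The known general bounds have the form $C^t t^{\alpha t}$. Rivasseau \cite{Riv} obtained $\alpha=1/3$ for coloured triangulations of spheres, and Danielsson \cite{Dan} announced $\alpha<0.31$ for simplicial spheres. Chapuy and Perarnau \cite{CP} showed that $1/6$ is the exact exponent for coloured, not necessarily simplicial, triangulations of orientable $3$-manifolds. They left the uncoloured case open.

Our first result gives the exact exponent for simplicial manifolds. If $m_t$ is the number of connected closed simplicial $3$-manifolds with $t$ tetrahedra, then
\[
C^{-t}\,t^{t/10}\le m_t\le C^t\,t^{t/10}
\]
for all large $t$ (Theorems~\ref{thm:upper} and~\ref{thm:lower}). So $1/10$ is the limit of every argument that applies to all $3$-manifolds. Our second result passes this limit for the first three classes of Durhuus and Pavelka: each has at most
\[
C^t\,t^{(1/10-\delta)t}
\]
members with $t$ tetrahedra (Corollary~\ref{cor:spheres}). The constant $\delta>0$ is very small. Its role is to show that spheres form a superexponentially small fraction of all $3$-manifolds. We do not settle the exponential question, and we obtain no comparable exponent for the two non-simplicial classes.

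The number $10$ comes from the theory of face numbers. Bagchi and Datta \cite{BD}, following Brehm and K\"uhnel \cite{BK}, averaged PL Morse theory over all orderings of the vertices. Burton, Datta, Singh and Spreer \cite{BDSS} proved the sharp inequality for vertex links that we use; see also Murai \cite{Murai}. Murai and Novik \cite{MN} deduced that the fundamental group needs at most $g_2/10$ generators. We turn their argument into an encoding of the triangulation. The principles that local gluings and planar pieces cost only exponential factors are those of \cite{DJ} and \cite{CP}.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:links} gives the encoding and the upper bound for manifolds. Section~\ref{sec:reduced} improves the estimate when all vertex links are flag. Section~\ref{sec:spheres} reduces the general case to this one and treats spheres, balls and nuclei. Section~\ref{sec:examples} constructs the manifolds that give the lower bound.

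\section{Preliminaries}\label{sec:prelim}

Complexes are counted up to isomorphism. The letter $C$ denotes an absolute constant, which may change from line to line.

\paragraph{Simplicial manifolds.}
A \emph{manifold} is a finite simplicial complex $K$ triangulating a connected closed $3$-manifold. We write $f_i$ for its number of $i$-faces, $t=f_3$, and $b_1(K)$ for its first rational Betti number. Vertex links are simplicial $2$-spheres, so $5\le f_0\le t$, and Euler's formula gives $f_1=t+f_0$. The invariant usually called $g_2$ is
\[
g(K)=f_1-4f_0+10=t-3f_0+10\le t .
\]

The link of an edge $e$ is a cycle, whose length is the \emph{degree} $\deg e$. The degrees sum to $6t$. An edge $uv$ has two \emph{ends}: the vertex $v$ of $\lk(u)$ and the vertex $u$ of $\lk(v)$. The neighbours of either end, in its $2$-sphere, form a copy of the cycle $\lk(uv)$.

A simplicial $2$-sphere is \emph{flag} if every clique of its graph is a face. In that case all degrees are at least $4$, there is no $K_4$, and the cycle of neighbours of a vertex has no chord. A \emph{nucleus} is a simplicial $3$-ball with all vertices on the boundary, in which every interior triangle has at most one boundary edge.

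\paragraph{Rooted complexes.}
A \emph{root} is a facet with an ordering of its vertices. A root of a $2$-sphere or of a manifold determines a canonical ordering of all its faces, for instance by breadth-first search. By \cite{Tutte}, there are at most $C^j$ rooted simplicial $2$-spheres with $j$ triangles.

\paragraph{Random induced subgraphs.}
For a graph $G$, let $G_p$ be the subgraph induced by retaining each vertex independently with probability $p$. We write $q=1-p$ and put
\[
I(G)=\int_0^1\mathbb E\,[\text{number of components of }G_p]\,dp .
\]
For a complex, $I$ refers to its graph. If $G$ has $m$ vertices, then $(m+1)(I(G)-1)$ is the separation index of \cite{BDSS}, because $\int_0^1p^kq^{m-k}\,dp=1/\bigl((m+1)\binom mk\bigr)$. In our notation, \cite[Theorem~1.1]{BDSS} gives the following.

\begin{theorem}[Burton--Datta--Singh--Spreer]\label{thm:bdss}
Every simplicial $2$-sphere $L$ with $m$ vertices satisfies
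\[
\df(L):=\frac{m+12}{20}-I(L)\ge0 .
\]
\end{theorem}

\section{Counting via vertex links}\label{sec:links}

The vertex links of a manifold can be listed in exponentially many ways. All superexponential growth therefore comes from the way their vertices are paired into edges. We show that a small part of this pairing determines the rest.

\subsection{From generating sets to triangulations}

\begin{definition}
A set $S$ of edges of a manifold $K$ is \emph{generating} if all edges can be obtained from it by repeating the following rules.
\begin{itemize}
\item[(T)] If two sides of a triangle of $K$ have been obtained, add the third.
\item[(Q)] If three sides of the link of an edge of degree $4$ have been obtained, add the fourth.
\end{itemize}
We put $r(K)=\min|S|-f_0+1$, the minimum being over generating sets.
\end{definition}

Each rule adds an edge whose endpoints are already joined by a path. Hence a generating set contains a spanning tree, and $0\le r(K)\le t+1$.

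\begin{lemma}\label{lem:code}
For $\rho\ge0$, at most $C^t t^{\rho}$ manifolds with $t$ tetrahedra satisfy $r(K)\le\rho$.
\end{lemma}

\begin{proof}
Choose a smallest generating set $S$ and a rooted spanning tree $F\subseteq S$. Root the link of each non-root vertex at a triangle whose first vertex is the end of the edge to its parent. Root the remaining link arbitrarily. List the links in depth-first order, visiting the children of a vertex in the canonical order of its link. The links have $4t$ triangles in total, so there are at most $C^t$ lists. We add four kinds of data.
\begin{enumerate}
\item For each vertex of each link, we record whether it is an end of an edge of $F$, of $S\setminus F$, or of neither.
\item For each edge of each link, we record whether it has degree $4$ in $K$.
\item For each edge $e$ of $K$ we choose a directed edge of $\lk(e)$, and record it at both ends of $e$, without recording which ends belong together.
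\item We record the pairing of the $2r(K)$ ends of edges of $S\setminus F$.
\end{enumerate}
The first two items have at most $C^t$ possibilities. So does the third, since $\prod_e(2\deg e)^2\le\prod_e4^{\deg e}=4^{6t}$. The last has at most $(2r(K))^{r(K)}\le C^tt^\rho$.

The list and items 1 and 4 determine the pairing of the ends of all edges of $S$. Whenever two ends have been paired, item 3 identifies their cycles of neighbours. We claim that both rules can now be carried out on the data.

For (T), suppose the ends of $uv$ and of $uw$ have been paired, and that $v,w$ are adjacent in $\lk(u)$. The identification along $uv$ locates $w$ in $\lk(v)$. The identification along $uw$ locates $v$ in $\lk(w)$. These are the ends of $vw$.

For (Q), let $\lk(uv)=(a,b,c,d)$, and suppose the ends of $cd$, $da$ and $ab$ have been paired. Start in the triangle $buv$ of $\lk(c)$ and cross the edge $uv$, which is marked by item 2. We arrive in the triangle $duv$. The identification along $cd$ takes us to the triangle $cuv$ of $\lk(d)$, where crossing $uv$ leads to $auv$. Repeating this along $da$ and $ab$, we arrive in the triangle $cuv$ of $\lk(b)$. We have thus found the partner of the vertex $b$ of $\lk(c)$.

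Both procedures give a correct pair whenever they apply, so no order of application needs to be recorded. Since $S$ is generating, they eventually pair all ends. We then know which vertex of $K$ each vertex of each link represents, and hence we know $K$.
\end{proof}

\subsection{Generating sets from random orderings}

Order the vertices of $K$. The \emph{lower link} of a vertex $u$ is the subgraph of $\lk(u)$ induced by the vertices preceding $u$. Form a set $S_{<}$ by choosing, for each $u$, one edge from $u$ to each component of its lower link.

This set is generating. Indeed, suppose all edges among the vertices preceding $u$ have been obtained. Rule (T), applied along paths in the lower link, then gives all edges from $u$ to these vertices.

Now order the vertices by independent uniform labels in $[0,1]$. Given that $u$ has label $p$, its lower link is distributed as $\lk(u)_p$. The links have $2f_1$ vertices in total, so
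\begin{equation}\label{eq:morse}
\mathbb E\,|S_<|-f_0+1=\sum_uI(\lk u)-f_0+1=\frac{g(K)}{10}-\sum_u\df(\lk u).
\end{equation}
By Theorem~\ref{thm:bdss}, it follows that $r(K)\le g(K)/10$. In particular $g(K)\ge0$. Lemma~\ref{lem:code} now gives our first bound.

\begin{theorem}\label{thm:upper}
For $k\ge0$, at most $C^t t^{k/10}$ manifolds with $t$ tetrahedra satisfy $g(K)\le k$. In particular, $m_t\le C^tt^{t/10}$.
\end{theorem}

\section{Structural properties of reduced manifolds}\label{sec:reduced}

\begin{definition}
A manifold is \emph{reduced} if every $3$-cycle in a vertex link is a triangle of that link.
\end{definition}

Suppose a link in a reduced manifold contains a $K_4$ on $a,b,c,d$. Then this link is the boundary of a tetrahedron. The cycle $bcd$ lies in $\lk(a)$, so $abcd$ is a face, and the manifold is the boundary $\partial\Delta^4$ of the $4$-simplex. In every other reduced manifold all vertex links are flag.

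In this section $K$ is reduced and different from $\partial\Delta^4$. We show that $r(K)$ is smaller than $g(K)/10$ by a linear amount. There are two sources of savings, and a discharging argument shows that they occur often.

Fix $N=10^4$. An edge of $K$ is \emph{heavy} if its degree exceeds $N$. A vertex of a $2$-sphere is a \emph{hub} if its degree exceeds $N$. Thus the hubs in the vertex links are the ends of heavy edges.

\subsection{Edges of degree four}

Let $A$ be the set of non-heavy edges that are opposite, in some tetrahedron, to an edge of degree $4$.

\begin{lemma}\label{lem:four}
We have
\[
r(K)\le\frac{g(K)}{10}-\sum_u\df(\lk u)-\frac{|A|}{N^4}.
\]
\end{lemma}

\begin{proof}
For each $e\in A$, fix an opposite edge $uv$ of degree $4$, and name the vertices so that $e=bc$ and $\lk(uv)=(a,b,c,d)$. Neither $a$ nor $d$ lies in $\lk(e)$. Otherwise $a,c,u,v$ would span a $K_4$ in $\lk(b)$, or $b,d,u,v$ would span one in $\lk(c)$.

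In a random ordering, consider the event that $a<c$, that $d<b<c$, and that $c$ precedes every vertex of $\lk(e)$. With $D=\deg e$, its probability is $3\,D!/(D+4)!\ge N^{-4}$. On this event $b$ is isolated in the lower link of $c$, so $e\in S_<$. Delete from $S_<$ every $e\in A$ whose event occurs. By \eqref{eq:morse}, it suffices to prove that the remaining set is generating.

Suppose all edges among the vertices preceding $c$ have been obtained. Rule (T) gives all edges from $c$ to those components of its lower link whose chosen edge was retained. The other components are single vertices $b$, which we treat in increasing order. Since $d<b$, the edge $cd$ has already been obtained. So have $da$ and $ab$, since $a,b,d$ precede $c$. Rule (Q) gives $bc$.
\end{proof}

\subsection{Edges of degree five and six}

We first extend Theorem~\ref{thm:bdss} to triangulations with parallel edges.

\begin{lemma}\label{lem:parallel}
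Let $L$ be a loopless map on the sphere with $m\ge3$ vertices, all of whose faces are triangles. Let $x$ be its number of edges minus its number of adjacent pairs of vertices. Then
\[
I(L)\le\frac{m+12}{20}+\frac{x}{30}.
\]
\end{lemma}

\begin{proof}
If $x=0$, this is Theorem~\ref{thm:bdss} for $m\ge4$, and $I(L)=3/4$ for $m=3$. Otherwise cut along two parallel edges with endpoints $a,b$, and close up each side by identifying these edges. Each side has an interior vertex. We obtain smaller maps $L_1,L_2$ of the same kind, with $m_1+m_2=m+2$ and $x_1+x_2=x-1$.

The number of components of $L_p$ is the sum of the numbers for the two sides, minus one if $a$ or $b$ is retained. Hence $I(L)=I(L_1)+I(L_2)-2/3$. The claim follows by induction, since $14/20-2/3=1/30$.
\end{proof}

Call a vertex of a $2$-sphere \emph{good} if it has degree $5$ and at most two hub neighbours, or degree $6$ and no hub neighbour.

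\begin{lemma}\label{lem:fivesix}
If $L$ is a flag $2$-sphere with $\gamma$ good vertices, then $\df(L)\ge\gamma/N^3$.
\end{lemma}

\begin{proof}
Choose greedily a set $X$ of at least $\gamma/(7N)$ good vertices, no two of which are adjacent or have a common neighbour that is not a hub. Write $X=X_5\cup X_6$ according to degree.

Delete each $v\in X$, and triangulate the polygon of its neighbours independently at random. For a pentagon, use one of the five triangulations, chosen uniformly. For a hexagon $(1,\dots,6)$, use the diagonals $13,35,15$ or the diagonals $24,46,26$, with equal probability. Call the result $L'$.

Since $L$ is flag, no diagonal is an edge of $L$. Two diagonals can be parallel only if both endpoints are hubs. Each vertex of $X_5$ has at most one such diagonal, which is used with probability $2/5$, and vertices of $X_6$ have none. If $L$ has $m$ vertices, Lemma~\ref{lem:parallel} therefore gives
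\begin{equation}\label{eq:Lprime}
\mathbb E\,I(L')\le\frac{m+12-|X|}{20}+\frac{|X_5|}{75}.
\end{equation}

We make the replacements one at a time, and bound the expected decrease in the number of components caused by replacing $v$. Condition on $p$, on the earlier replacements, and on which vertices other than $v$ are retained.
\begin{itemize}
\item If no neighbour of $v$ is retained, the expected decrease is $p$.
\item If the retained neighbours form one arc, or the whole polygon, it is $0$.
\item Suppose they form two arcs, which the new diagonals join with probability $\pi$. The vertex $v$ joins them with probability $p$. The expected decrease is $0$ if the arcs are connected in some other way, and $\pi-p$ otherwise. It is thus at most $(\pi-p)_+$.
\item If they are three alternate vertices of a hexagon, the same reasoning gives at most $2(1/2-p)_+$.
\end{itemize}
The cases with two arcs are listed below, up to rotation and reflection.
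\[
\begin{array}{c|c|c|c|c}
\deg v&\text{retained neighbours}&\text{copies}&\text{probability of each}&\pi\\ \hline
5&1,3&5&p^2q^3&2/5\\
5&1,3,4&5&p^3q^2&3/5\\ \hline
6&1,3&6&p^2q^4&1/2\\
6&1,4&3&p^2q^4&0\\
6&1,3,4&12&p^3q^3&1/2\\
6&1,3,4,5&6&p^4q^2&1/2\\
6&1,2,4,5&3&p^4q^2&1
\end{array}
\]
For $v\in X_5$, the expected decrease of $I$ is at most
\[
\frac1{42}+5\int_0^{2/5}p^2q^3\Bigl(\frac25-p\Bigr)dp+5\int_0^{3/5}p^3q^2\Bigl(\frac35-p\Bigr)dp<0.036 ,
\]
the two integrals being less than $0.00097$ and $0.00145$. For $v\in X_6$, the terms containing $(1/2-p)_+$ have total coefficient
\[
6p^2q^4+16p^3q^3+6p^4q^2=p^2q^2(6+4pq)\le7p^2q^2 .
\]
So the expected decrease is at most
\[
\frac1{56}+7\int_0^{1/2}p^2q^2\Bigl(\frac12-p\Bigr)dp+3\int_0^1p^4q^3\,dp=\frac1{56}+\frac7{384}+\frac3{280}<0.047 .
\]
Together with \eqref{eq:Lprime}, this yields
\[
\df(L)\ge\Bigl(\frac1{20}-\frac1{75}-0.036\Bigr)|X_5|+\Bigl(\frac1{20}-0.047\Bigr)|X_6|\ge\frac{|X|}{2000}\ge\frac{\gamma}{N^3}.\qedhere
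\]
\end{proof}

\subsection{A linear saving}

From now on, $\delta=10^{-22}$. We have not tried to optimize this value.

\begin{proposition}\label{prop:reduced}
Every reduced manifold satisfies $r(K)\le(1/10-\delta)\,g(K)$.
\end{proposition}

\begin{proof}
For $\partial\Delta^4$ both sides vanish, so assume that all links are flag. Let $P$ be the set of edges of degree $5$. Let $Q$ be the set of edges of degree $6$ that share no tetrahedron with a heavy edge. Let $s$ be the number of tetrahedra containing an edge of $A\cup P\cup Q$.

Put $\varepsilon=1/400$. Each edge distributes one unit of charge among the tetrahedra containing it. An edge of degree $6$ outside $Q$ gives $1/6+5\varepsilon$ to one tetrahedron that contains a heavy edge, and $1/6-\varepsilon$ to the other five. All other edges distribute their charge equally. No edge gives more than $1/4$ to a tetrahedron, so no tetrahedron receives more than $3/2$.

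Consider a tetrahedron with no edge in $A\cup P\cup Q$. In it, every edge of degree $4$ is opposite to a heavy edge. If it has no heavy edge, then each of its edges gives it at most $1/6-\varepsilon$, for a total of at most $0.985$. Otherwise, a pair of opposite edges gives at most $1/4+1/N$ if it contains a heavy edge, and at most $1/3+10\varepsilon$ if not. The total is then at most $1/4+1/N+2/3+20\varepsilon<0.985$. Therefore
\[
t<f_1\le0.985\,(t-s)+1.5\,s,
\]
and so
\[
t/35<s\le N|A|+6(|P|+|Q|).
\]

There are at most $6t/N$ heavy edges, and hence at most $12t/N$ hubs in all links together. In a single link, let $H$ be the set of hubs and $Y$ the set of vertices of degree $5$ with at least three hub neighbours. The edges between $Y$ and $H$ form a planar bipartite graph. Thus $3|Y|\le2(|Y|+|H|)$, that is, $|Y|\le2|H|$. Every end of an edge of $Q$ is good. So the total number $\gamma$ of good vertices in all links is at least $|P|+|Q|-24t/N$, and
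\[
N|A|+6\gamma\ge\frac t{35}-\frac{144\,t}{N}\ge\frac t{100}.
\]
Lemmas~\ref{lem:four} and~\ref{lem:fivesix} now give
\[
\frac{g(K)}{10}-r(K)\ge\frac{|A|}{N^4}+\frac{\gamma}{N^3}\ge\frac{N|A|+6\gamma}{N^5}\ge\delta t\ge\delta\,g(K).\qedhere
\]
\end{proof}

\section{Counting spheres, balls, and nuclei}\label{sec:spheres}

\subsection{Reduction to reduced manifolds}

We use two classical moves, going back to Walkup \cite{Walkup}. Suppose $abc$ is a $3$-cycle in $\lk(u)$ that is not a triangle of $\lk(u)$.

If $abc$ is not a face of $K$, we perform a \emph{split}. The cycle divides $\lk(u)$ into discs $D'$ and $D''$. Replace the star of $u$ by the cones over $D'\cup abc$ and $D''\cup abc$, with new apexes $u'$ and $u''$. The topological type is unchanged, $t$ increases by $2$, $f_0$ increases by $1$, and $g$ decreases by $1$.

If $abc$ is a face of $K$, we perform a \emph{cut}. The four triangles on $u,a,b,c$ form a $2$-sphere in $K$ that does not bound a tetrahedron. Cut along it, and fill each of the two boundary spheres with a tetrahedron. This increases $t$ by $2$ and $f_0$ by $4$. If the sphere separates, we obtain two manifolds, over which both $g$ and $b_1$ are additive. If it does not, $g$ decreases by $10$ and $b_1$ by $1$.

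The next theorem says that only cuts of the last kind are expensive to undo. Its proof is in the spirit of the encodings of local moves in \cite{STT}.

\begin{theorem}\label{thm:main}
For $k,b\ge0$, the number of manifolds with $t$ tetrahedra, $g(K)\le k$ and $b_1(K)\le b$ is at most
\[
C^t\,t^{(1/10-\delta)k+10\delta b}.
\]
\end{theorem}

\begin{proof}
Apply the moves for as long as possible. Suppose that at some stage we have made $s$ splits, $h$ non-separating cuts and $c$ separating cuts. Since $g\ge0$ on each component, $s+10h\le g(K)\le t$. Each component has at least five vertices, so $5(c+1)\le f_0+s+4h+4c$, and $c\le2t$. The process therefore stops after at most $3t$ moves. It ends with reduced manifolds $K_0,\dots,K_c$, having at most $7t$ tetrahedra in total, and
\[
\sum_i g(K_i)\le g(K)-10h,\qquad h\le b_1(K).
\]

We next explain how to recover $K$. Regard a complex as a set of tetrahedra with gluings between their faces. A move removes no tetrahedron. It inserts two \emph{twins}, with a natural bijection between their vertices. It also replaces three or four gluings $\alpha\,|\,\beta$ by pairs of gluings $\alpha\,|\,\psi$ and $\psi'\,|\,\beta$, where $\psi$ and $\psi'$ are corresponding faces of the twins. In a split, the two remaining faces of the twins are glued to each other; call them \emph{special}.

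Define a walk in the final complex as follows. Leave a tetrahedron through a given face. Whenever we enter an inserted tetrahedron through a non-special face, jump to its twin and leave through the corresponding face. Stop on entering an original tetrahedron or on reaching a special face. Along the way, compose the identifications of triangles. Induction on the number of moves shows two things.
\begin{enumerate}
\item The walk from a face of an original tetrahedron recovers the gluing of that face in $K$.
\item The walk from a special face ends at the special face of its twin, recovers the bijection between these twins, and passes only through pairs inserted later.
\end{enumerate}
Suppose we are given the $K_i$, with the inserted tetrahedra and special faces marked, together with the twins created by cuts and their bijections. We can find the other twins by repeatedly following a walk from a special face that meets only pairs already known. Such a walk is always available, since by (2) the latest unknown pair provides one. Then (1) recovers $K$.

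It remains to count these data. The $c+h$ pairs created by cuts form a connected graph on the $c+1$ components. Choose a rooted spanning tree, and root each non-root component at the tetrahedron that joins it to its parent. Root the remaining component arbitrarily, and list the components in depth-first order, as in Lemma~\ref{lem:code}. The marks, the bijections and the pairs in the tree then have at most $C^t$ possibilities. The other $h$ pairs have at most $C^tt^h$.

There are at most $C^t$ choices for $h$, for the sizes $t_i$ of the components, and for the numbers $g(K_i)$. Given these, Lemma~\ref{lem:code} and Proposition~\ref{prop:reduced} leave at most $24t_i\,C^{t_i}(7t)^{(1/10-\delta)g(K_i)}$ choices for the $i$th rooted component. The total is at most $C^t$ times $t$ raised to the largest possible value of
\[
h+(1/10-\delta)(g(K)-10h)=(1/10-\delta)\,g(K)+10\delta h .
\]
This value is at most $(1/10-\delta)k+10\delta b$.
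\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:spheres}
Each of the following classes has at most $C^t\,t^{(1/10-\delta)t}$ members with $t$ tetrahedra:
\begin{enumerate}
\item simplicial $3$-spheres, and more generally manifolds with $b_1=0$;
\item simplicial $3$-balls;
\item nuclei.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $k=t$ and $b=0$ in Theorem~\ref{thm:main}.

For (2), let $B$ be a ball with $t$ tetrahedra and $f_0$ vertices, of which $v\ge4$ lie on the boundary. Coning off the boundary gives a sphere $K$ with $t+2v-4\le5t$ tetrahedra and $f_0+1$ vertices. Although $K$ is larger than $B$, it satisfies
\[
g(K)=t+2v-3f_0+3\le t-v+3\le t .
\]
The ball is determined by $K$ and the cone vertex. So the number of balls is at most
\[
\sum_{t'\le5t}t'\,C^{t'}(5t)^{(1/10-\delta)t},
\]
which has the required form. Finally, nuclei are balls.
\end{proof}

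\section{Examples attaining the bound}\label{sec:examples}

To match Theorem~\ref{thm:upper}, we need about one freely chosen gluing for every ten tetrahedra. We use stacked manifolds in the sense of Walkup \cite{Walkup}. The difficulty is that almost all vertices must be identified in large groups, while the complex must remain simplicial.

\paragraph{The block.}
Start with $\partial\Delta^4$ on vertices $x_i$, $i\in\mathbb Z/5$. Subdivide the facet missing $x_i$ by a new vertex $y_i$, for each $i$. The result is a $3$-sphere with $20$ facets, which we call a \emph{block}. Its \emph{ports} are the five ordered facets
\[
P_i=(y_i,\,x_{i+1},\,x_{i+2},\,x_{i+3}),
\]
whose positions we number $0,1,2,3$. To \emph{glue} two ports, remove both facets and identify their boundaries, exchanging positions $0$ and $1$ and preserving positions $2$ and $3$.

No two ports of a block share a triangle. Moreover, the $15$ other facets are connected through triangles. Indeed, the three that contain $y_i$ are mutually adjacent, and one of them is adjacent to one containing $y_{i+2}$, across the triangle on the $x_j$ with $j\ne i,i+2$.

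\begin{theorem}\label{thm:lower}
For all sufficiently large $t$, we have $m_t\ge C^{-t}\,t^{t/10}$.
\end{theorem}

\begin{proof}
Take $n$ numbered blocks, with $n$ even and large. Pair $P_0$ of block $j$ with $P_2$ of block $j+1$, for $j<n$; call these pairs the \emph{backbone}. Choose a perfect matching of the $3n$ ports $P_1,P_3,P_4$. The backbone and the matching form a connected multigraph $G$ on the blocks. We will delete a few matching edges, leaving their ports as facets, and glue the remaining pairs.

\medskip\noindent\emph{Short cycles.}
Put $\ell=\lfloor\frac12\log_5n\rfloor$, and let the matching be uniformly random. Every cycle of $G$ contains a matching edge, so it can be traversed with such an edge last. A traversal of length $k\le\ell$ is specified by its first block and its $k$ exit ports. Revealing matching edges as they are used, the last one returns to the first block with probability at most $2/n$. The expected number of cycles of length at most $\ell$ is thus at most $2\sum_{k\le\ell}5^k\le3\sqrt n$.

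Keep the matchings with at most $6\sqrt n$ such cycles, which are at least half of all matchings. Delete a matching edge from each of these cycles. The girth now exceeds $\ell$.

\medskip\noindent\emph{Large vertex classes.}
The vertex $x_j$ occupies position $1$ of $P_{j-1}$, position $2$ of $P_{j-2}$ and position $3$ of $P_{j-3}$. Let $H$ be the graph on the $5n$ vertices of type $x$ whose edges are the identifications in positions $2$ and $3$. It has maximum degree $2$, and its paths and cycles project to non-backtracking walks in $G$. Two edges at a vertex of $H$ come from ports with consecutive indices, so they cannot both come from the backbone.

Put $\lambda=\lfloor\ell/3\rfloor-1$. By the girth condition, a component of $H$ with at most $\lambda$ vertices is a path. A component with $k>\lambda$ vertices can be broken into paths with at most $\lambda$ vertices by deleting $O(k/\lambda)$ matching edges. Do this for all components. In total we have deleted $R=O(n/\log n)$ matching edges.

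\medskip\noindent\emph{The result is simplicial.}
Glue copies of the blocks along the universal covering tree of the remaining graph, obtaining $\widetilde K$. A class of identified vertices is either a single vertex of type $y$, or a lifted path of $H$ with some vertices of type $y$ attached as leaves. So the blocks containing a given vertex of $\widetilde K$ form a subtree of diameter at most $\lambda+1$. In particular, $\widetilde K$ is a locally finite iterated connected sum of blocks, and hence a simplicial $3$-manifold.

If a nontrivial deck transformation moved a vertex of $\widetilde K$ by graph distance at most $2$, it would move a block by distance at most $3(\lambda+1)\le\ell$ in the tree. This contradicts the girth condition. Hence the quotient $K$ is a simplicial complex with the same vertex links as $\widetilde K$. It is a manifold with
\[
t'=20n-2\Bigl(n-1+\frac{3n}2-R\Bigr)=15n+2+2R
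\]
tetrahedra.

\medskip\noindent\emph{Counting.}
Root $K$ at a fixed non-port facet of the first block. By crossing triangles inside the blocks and along the backbone, we identify the non-port facets of every block. Crossing the triangles of the other ports then reveals the retained matching edges. Each $K$ thus arises from at most $24t'$ partial matchings, and each of these from at most $(2R)^R\le C^n$ perfect matchings. There are $(3n-1)!!\ge C^{-n}n^{3n/2}$ perfect matchings. Consequently,
\[
m_{t'}\ge C^{-n}n^{3n/2}\qquad\text{for some }t'=15n+O(n/\log n).
\]

Finally, connected sum with $\partial\Delta^4$ adds three tetrahedra, and connected sum with the join of two $3$-cycles adds seven. Either operation can be undone once we know the four gluing vertices and the side that was added. So each loses only a factor polynomial in the size. Every integer at least $12$ is a sum of threes and sevens. Given $t$, choose $n$ even with $t-15n=O(t/\log t)$ and $t\ge t'+12$. Then
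\[
m_t\ge C^{-n}\,n^{3n/2}\,t^{-O(t/\log t)}\ge C^{-t}\,t^{t/10}.\qedhere
\]
\end{proof}

The matching bounds also describe a typical manifold. The statement about vertices below is the simplicial analogue of a result of Chapuy and Perarnau \cite{CP}.

\begin{corollary}
There is a constant $M$ such that, for all large $t$, a uniformly random manifold with $t$ tetrahedra satisfies
\[
f_0\le\frac{Mt}{\log t}\qquad\text{and}\qquad\frac t{10}-\frac{Mt}{\log t}\le b_1\le\frac t{10}
\]
with probability at least $1-e^{-t}$. The probability that it is a sphere is at most $C^t\,t^{-\delta t}$.
\end{corollary}

\begin{proof}
The inequality $b_1\le g/10\le t/10$ always holds \cite{Murai,MN}. Put $z=Mt/\log t$. By Theorem~\ref{thm:upper}, at most $C^tt^{t/10-3z/10}$ manifolds have $f_0\ge z$. By Theorem~\ref{thm:main}, at most $C^tt^{t/10-10\delta z}$ have $b_1\le t/10-z$. Divide by the bound of Theorem~\ref{thm:lower} and take $M$ large. The last assertion follows in the same way from Corollary~\ref{cor:spheres}.
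\end{proof}

\end{document}
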